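\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Structural stability over non-archimedean fields]
{Structural stability is dense over rich valued fields, but not over $\C_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complete algebraically closed non-archimedean fields over
which structurally stable parameters are dense in every algebraic family of
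finitely many maps, in any dimension. The field of complex Puiseux series is
one of them. Over this field, the conjugacies are isometries and form a
holomorphic motion of the whole space. Over $\C_p$, density already fails for
endomorphisms of $\PP^n$: for all $n\ge2$ and $d\ge2$, the maps with a multiple
periodic point are dense in an explicit open set of maps of degree~$d$.
\end{abstract}

\maketitle

\section{Introduction}

A large ground field is usually seen as a source of difficulties in
non-archimedean geometry, since Berkovich spaces over it need not be
metrizable. With applications to dynamics in mind, J.~Poineau proved
in~\cite{Poi} that sequences can be used all the same. His method is to
descend to a small subfield and then to lift. We shall see that, for dynamics,
a large field is in fact an advantage. The size of the field decides one of
the first questions of the subject: can every system be approximated by a
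structurally stable one, that is, by one which is conjugate to all its
neighbours?

For rational maps of the Riemann sphere the answer is positive
(\cite{MSS}, \cite{McS}). In higher dimension it is negative, both over the
reals (\cite{Sma}) and over the complex numbers (\cite{Buz}, \cite{BT},
\cite{Duj}). Over non-archimedean fields, the question has been studied in one
variable. J.~Lee~\cite{Lee} and R.~Benedetto and J.~Lee~\cite{BL} gave
sufficient conditions for stability on the Julia set, and
T.~Silverman~\cite{Sil} proved a $\lambda$-lemma. We know of no earlier result
on the density of stable maps in dimension two or more.

In this text we prove three results. First, stable parameters are dense in
every algebraic family of finitely many maps if and only if the ground field
is \emph{rich} (Theorem~\ref{thm:dichotomy}). Any field whose residue field
has infinite transcendence degree is rich. In residue characteristic zero, a
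field is rich unless it is the completed algebraic closure of a finitely
generated field. Secondly, over the completed field of complex Puiseux series,
which governs degenerations of complex maps (\cite{Kiw}), and over many other
fields, the conjugacies are isometries close to the identity and every point
moves analytically with the parameter (Theorem~\ref{thm:motion}). Over these
fields, the theorem of Ma\~n\'e, Sad and Sullivan therefore holds in all
dimensions. Thirdly, over $\C_p$ and for all $n,d\ge2$, there is a non-empty
open set of endomorphisms of $\PP^n$ of degree~$d$ which contains no stable
map, even if arbitrary bijections are accepted as conjugacies
(Theorem~\ref{thm:Cp} and Corollary~\ref{cor:Cp}).

Let us indicate the limits of these statements. For a general rich field, the
conjugacies of the first theorem live on the spherical completion, and we do
not claim that they are close to the identity. For a general field which is
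not rich, our unstable family consists of several maps. Only over $\C_p$ do we
obtain it with a single map.

\medskip

The positive results are easy to explain on an example. Take the maps $z^2+c$
over the field of complex Puiseux series in~$t$, with $c=\pi+O(t)$. A non-zero
polynomial with rational coefficients has absolute value~$1$ at all these
parameters. They are thus indistinguishable over~$\Q$, and we may hope to
exchange them by isometric automorphisms of the ground field. Such
automorphisms conjugate the maps. In general, we descend the family to a small
subfield, as in~\cite{Poi}, and look for a polydisc of parameters which lies
over a single Berkovich point of the small field. The use of automorphisms to
compare points of the same type is classical in model theory. For one
definable family of sets, isometric trivializations are provided by
I.~Halupczok~\cite{Hal}. Here we have to trivialize the graphs of all iterates
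at once.

In Section~\ref{sec:fields}, we construct the automorphisms. The main point is
that, in residue characteristic zero, an analytic motion of a subfield extends
to the whole field. In Section~\ref{sec:discs}, we define rich fields and find
the polydiscs.

Section~\ref{sec:words} is independent of the previous two and deals
with~$\C_p$. We consider two maps of a polydisc which contract all directions
but one. Limits of words in these maps yield a $\Q_p$-vector space of vector
fields in the remaining direction. When a certain eigenvalue is algebraic
over~$\Q_p$, its minimal polynomial produces a saddle-node in this space. The
eigenvalue is algebraic for a dense set of parameters, precisely because
$\C_p$ is small. Skew products over a horseshoe are a classical source of
robust phenomena (\cite{GI}). For $p$-adic logarithms of maps and the
associated Lie algebras, see \cite{Poo} and~\cite{CX}.

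The dynamical statements are deduced in Section~\ref{sec:dyn}.

\medskip
\noindent\textbf{Notations.}
The letter $K$ denotes an algebraically closed field, complete for a
non-trivial ultrametric absolute value. We write $K^\circ$ for its valuation
ring and $\widetilde K$ for its residue field. Subfields carry the induced
absolute value and need not be complete. For a subfield $E$, we write $E^c$
for the closure in $K$ of the algebraic closure of~$E$. It is algebraically
closed. We fix a maximal immediate extension $\check K$ of~$K$. It is
spherically complete and algebraically closed.

A \emph{polydisc} is a set $\{z\in K^N:\max_i|z_i-c_i|\le r\}$ with
$r\in|K^*|$. The set of $K$-points of a variety has the topology given by the
absolute value. In an integral variety, the $K$-points of a proper Zariski
closed subset are nowhere dense. We give $\PP^m(K)$ the chordal metric, and we
write $\End_d(\PP^n)$ for the variety of endomorphisms of degree~$d$.

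An \emph{Abhyankar family} over a subfield $E$ is the union $T$ of two
families: one of elements of absolute value~$1$ whose residues are
algebraically independent over~$\widetilde E$, and one of non-zero elements
whose absolute values are multiplicatively independent modulo $|E^*|$.
Polynomials over $E$ then satisfy
\begin{equation}\label{eq:gauss}
\Big|\sum_J c_JT^J\Big|=\max_J|c_J|\,|T^J|.
\end{equation}

\section{Some results on valued fields}\label{sec:fields}

We begin with a statement that is valid in all characteristics.

\begin{lem}\label{lem:kaplansky}
Let $E$ and $E'$ be subfields of $\check K$ with the same residue field and
the same value group. Every isometric isomorphism $\sigma:E\to E'$ extends to
an isometric automorphism of~$\check K$.
\end{lem}

\begin{proof}
Let $T$ be a maximal Abhyankar family of $\check K$ over~$E$. It is also one
over~$E'$. By~\eqref{eq:gauss}, $\sigma$ extends to an isometric isomorphism
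$E(T)\to E'(T)$ fixing~$T$. Two extensions of an absolute value to an
algebraic closure are conjugate. Hence $\sigma$ extends to an isometric
isomorphism between the algebraic closures of these fields in~$\check K$. The
field $\check K$ is a maximal immediate extension of both. By Kaplansky's
theorem~\cite{Kap}, the maximal immediate extension of an algebraically closed
valued field is unique up to isomorphism over that field. The result follows.
\end{proof}

We now want automorphisms that depend analytically on parameters
$u=(u_1,\dots,u_N)$. For $r>0$ and $\varphi=\sum\varphi_Ju^J\in K[[u]]$, put
$\|\varphi\|_r=\sup_J|\varphi_J|r^{|J|}$. The series of finite norm form a
Banach ring. Those which satisfy $\|\varphi\|_r=|\varphi(0)|\ne0$ form a
multiplicative group.

\begin{defi}
A \textbf{motion of radius $r$} of a subfield $E$ of $K$ is a ring
homomorphism $\Phi:E\to K[[u]]$ such that $\Phi(x)(0)=x$ and
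$\|\Phi(x)\|_r\le|x|$ for all $x\in E$.
\end{defi}

A motion of radius $r$ is also a motion of any smaller radius. For the rest of
this section, we assume that \emph{$\widetilde K$ has characteristic zero}.

\begin{lem}\label{lem:algebraic}
A motion of radius $r$ of $E$ extends to a motion of radius $r$ of~$E^c$.
\end{lem}

\begin{proof}
A motion extends by continuity to the closure of its field. It is therefore
enough to pass from a complete field $E$ to its algebraic closure~$\bar E$. By
Hensel's lemma in $K[[u]]$, $\Phi$ extends uniquely to a homomorphism
$\bar E\to K[[u]]$ with $\Phi(x)(0)=x$. Let $E'$ be the set of $x\in\bar E$
such that $\Phi(x)$ converges for $|u|<r$. It is an $E$-subalgebra of
$\bar E$, hence a field.

Let $x\in E'$ have minimal polynomial $X^e+c_1X^{e-1}+\dots+c_e$ over~$E$. As
$E$ is complete, $|c_i|\le|x|^i$. For $|u|<r$, the value $\Phi(x)(u)$ is a
root of a monic polynomial which obeys the same bounds, so
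$|\Phi(x)(u)|\le|x|$. The maximum principle gives $\|\Phi(x)\|_r\le|x|$. It
remains to show that $E'=\bar E$.

Let $\mathcal O$ be the ring of series of norm at most~$1$. It is
$(u)$-adically closed, and an element of $\mathcal O$ whose constant term has
absolute value~$1$ is invertible in~$\mathcal O$. Let $x$ be a root of a monic
polynomial $Q\in E^\circ[X]$ with $|Q'(x)|=1$. Newton's iteration for
$\Phi(Q)$, started at the constant~$x$, stays in $\mathcal O$ and converges
$(u)$-adically to~$\Phi(x)$. Thus $E'$ contains the maximal unramified
extension of~$E$.

Now let $x^e=y$ with $y\in E'^*$. Then $\Phi(x)=x\,(\Phi(y)/y)^{1/e}$. The
binomial series has its coefficients in $\Q\subset K^\circ$, so $\Phi(x)/x$
lies in $\mathcal O$ and $x\in E'$. In residue characteristic zero, $\bar E$
is generated by radicals over the maximal unramified extension. Hence
$E'=\bar E$.
\end{proof}

\begin{lem}\label{lem:transcendental}
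Let $\Phi$ be a motion of radius $r$ of a field $E=E^c$. Let
$x\in K\setminus E$, and let $\delta>0$ be the distance from $x$ to~$E$. Then
$\Phi$ extends to a motion of radius $r'$ of $E(x)$ in each of the following
cases:
\begin{enumerate}[\it i)]
\item $K$ is spherically complete and $r'=r$;
\item $r'<r$;
\item $r'=\min(\delta,r\delta/|x|)$. In this case we may require that
$\Phi(x)=x+u_i$, for any given~$i$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\delta\le|x|$, so $r'\le r$ in all cases. The element $x$ is
transcendental over~$E$, and the group $E(x)^*$ is generated by $E^*$ and the
elements $x-c$ with $c\in E$. It is therefore enough to find a series
$\varphi$, the image of~$x$, such that $\varphi(0)=x$ and
\begin{equation}\label{eq:step}
|\varphi_J-\Phi(c)_J|\,r'^{|J|}\le|x-c|\qquad(c\in E,\ J\ne0).
\end{equation}

\emph{i)} We argue as in the ultrametric Hahn--Banach theorem. For fixed~$J$,
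condition~\eqref{eq:step} asks that $\varphi_J$ belong to a family of discs.
Any two of them meet, since
\[|\Phi(c)_J-\Phi(c')_J|\,r^{|J|}\le|c-c'|\le\max(|x-c|,|x-c'|).\]
They have a common point by spherical completeness.

\emph{ii)} Choose $c_0\in E$ with $|x-c_0|\le(r/r')\delta$, and put
$\varphi=x-c_0+\Phi(c_0)$. For $c\in E$ we have $|c_0-c|\le(r/r')|x-c|$. The
left-hand side of~\eqref{eq:step} equals $|\Phi(c_0-c)_J|\,r'^{|J|}$, which is
at most $(r'/r)|c_0-c|$.

\emph{iii)} Put $\varphi=x+u_i$. For $c\in E$ we have
$|c|\le(|x|/\delta)|x-c|$. The left-hand side of~\eqref{eq:step} is at most
$\max(r',|c|r'/r)$, hence at most $|x-c|$.
\end{proof}

\begin{defi}
The field $K$ is \textbf{well generated} if it is spherically complete, or if
$K=\Q(T,Y)^c$ for an Abhyankar family $T$ over $\Q$ and a countable set~$Y$.
\end{defi}

This includes the fields of Hahn series and the fields with a countable dense
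subset. It also includes the completed field of complex Puiseux series in~$t$:
take for $T$ a transcendence basis of $\C$ together with~$t$.

\begin{thm}\label{thm:extension}
Suppose that $K$ is well generated. A motion of radius $r$ of a countable
subfield $E$ extends to a motion of $K$ of any radius $r'<r$.
\end{thm}

\begin{proof}
If $K$ is spherically complete, apply Zorn's lemma together with
Lemmas~\ref{lem:algebraic} and~\ref{lem:transcendental}~\emph{i)}.

Suppose that $K=\Q(T,Y)^c$. A countable subfield has a countable residue field
and a countable value group. Removing a suitable countable part from $T$
therefore leaves an Abhyankar family over it. Put $F_0=E(Y)$, and let
$F_{j+1}$ be generated over $F_j$ by the part removed for~$F_j$. The field
$F=\bigcup F_j$ is countable. The family $T'$ of elements which are never
removed is an Abhyankar family over~$F$, and $K=F(T')^c$.

Enumerate $F$ and choose radii $r>r_1>r_2>\dots>r'$. Using
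Lemmas~\ref{lem:algebraic} and~\ref{lem:transcendental}~\emph{ii)} in turn,
with radius $r_j$ at the $j$-th step, we extend $\Phi$ to a motion of
radius~$r'$ of~$F$. We extend it to $F[T']$ by sending each element of $T'$ to
itself. The required bound holds on $F[T']$ by~\eqref{eq:gauss}, and therefore
on $F(T')$. We conclude by Lemma~\ref{lem:algebraic}.
\end{proof}

\begin{lem}\label{lem:auto}
Let $\Phi$ be a motion of radius $r$ of~$K$. For $|u|<r$, the map
$\sigma_u:x\mapsto\Phi(x)(u)$ is an isometric automorphism of~$K$, and
$|\sigma_u(x)-x|\le(|u|/r)\,|x|$.
\end{lem}

\begin{proof}
The inequality follows from the definition and shows that the ring
homomorphism $\sigma_u$ is isometric. The additive map $\mathrm{id}-\sigma_u$
is a strict contraction of the complete group~$K$. Hence
$\sum_{j\ge0}(\mathrm{id}-\sigma_u)^j$ is an inverse of~$\sigma_u$.
\end{proof}

\section{Generic polydiscs}\label{sec:discs}

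The characteristics of $K$ and $\widetilde K$ are again arbitrary.

\begin{defi}
Let $k$ be a subfield of~$K$. A polydisc in $K^N$ is \textbf{$k$-generic} if
it meets no hypersurface defined over~$k$. The field $K$ is \textbf{rich} if
$K^N$ contains a $k$-generic polydisc for every $N$ and every finitely
generated subfield~$k$.
\end{defi}

\begin{lem}\label{lem:everywhere}
If $K$ is rich and $k$ is finitely generated, then every polydisc contains a
$k$-generic polydisc.
\end{lem}

\begin{proof}
Write the polydisc as $c+\rho\,(K^\circ)^N$ and choose $\varpi\in K$ with
$0<|\varpi|<1$. Let $B$ be a $k(c,\rho,\varpi)$-generic polydisc. Then
$c+\rho\varpi^jB$ is suitable for large~$j$.
\end{proof}

\begin{prop}\label{prop:rich}
\leavevmode
\begin{enumerate}[\it i)]
\item If $\widetilde K$ has infinite transcendence degree over its prime
field, or if $|K^*|$ has infinite dimension over~$\Q$, then $K$ is rich.
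\item If $K=k^c$ for some finitely generated field~$k$, then $K$ is not rich.
In particular, $\C_p$ is not rich.
\item In residue characteristic zero, the fields in ii) are the only ones
which are not rich.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{i)} Let $k$ be finitely generated. By Abhyankar's inequality,
$\widetilde k$ has finite transcendence degree and $|k^*|$ has finite rational
rank. So $K$ contains an Abhyankar family $(a_1,\dots,a_N)$ over~$k$. Every
$b$ with $|b_i-a_i|<|a_i|$ for all $i$ is again such a family.
By~\eqref{eq:gauss}, it lies on no hypersurface defined over~$k$.

\emph{ii)} Every disc contains an element which is algebraic over~$k$.

\emph{iii)} Suppose that $K$ is not of this form, and let $k$ be finitely
generated. Choose successively $a_i\notin k(a_1,\dots,a_{i-1})^c$ for
$i=1,\dots,N$. Start from the constant motion of~$k$.
Lemmas~\ref{lem:algebraic} and~\ref{lem:transcendental}~\emph{iii)} extend it
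to a motion of $k(a)$, of some radius $r>0$, with $\Phi(a_i)=a_i+u_i$. For a
non-zero polynomial $P$ over~$k$, we get $\|P(a+u)\|_r=|P(a)|\ne0$. Hence
$P(a+u)\ne0$ whenever $|u|<r$.
\end{proof}

The condition in \emph{ii)} belongs to the theory of topological transcendence
degree, for which we refer to~\cite{Tem}. We now show that the points of a
generic polydisc cannot be told apart over~$k$.

\begin{thm}\label{thm:homogeneous}
Suppose that $K$ is rich. Let $k$ be a finitely generated subfield, $S$ a
geometrically integral $k$-variety of dimension~$N$, and $V$ a non-empty open
subset of~$S(K)$. There is a non-empty open subset $V'$ of $V$ with the
following properties.
\begin{enumerate}[\it i)]
\item For all $a,b\in V'$, some isometric $k$-automorphism of $\check K$
sends $a$ to~$b$.
\item Suppose that $K$ has residue characteristic zero and is well generated.
For every $a\in V'$ there is a motion of $K$ in $N$ variables, constant on $k$
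and of some radius~$r$, such that $u\mapsto\sigma_u(a)$ is an analytic chart
from $\{|u|<r\}$ onto a neighbourhood of~$a$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $V$ is Zariski dense, we may assume that $S=\operatorname{Spec}A$ is
affine and has an \'etale map $t$ to the affine $N$-space over~$k$. By the
implicit function theorem, $t$ has an analytic section $\psi$ over some
polydisc~$B$, whose image $V'$ is open and contained in~$V$. By
Lemma~\ref{lem:everywhere}, we may assume that $B$ is $k$-generic. Let $r_0$
be its radius.

Let $g\in A$ be non-zero. It is algebraic over $k[t]$, so it divides a
non-zero element of~$k[t]$. Therefore $g\circ\psi$ has no zero on~$B$ and is a
unit of the Tate algebra of~$B$. Fix $c\in B$ and put $a=\psi(c)$. The
description of the units of a Tate algebra gives
\begin{equation}\label{eq:unit}
g(\psi(c+u))=g(a)\,(1+h(u)),\qquad g(a)\ne0,\quad\|h\|_{r_0}<1.
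\end{equation}
The same then holds for every non-zero $g\in k(S)$.

For $b\in V'$, the map $g(a)\mapsto g(b)$ is thus a $k$-isomorphism
$k(a)\to k(b)$, and $|g(b)-g(a)|<|g(a)|$ for $g\neq0$. This map is isometric,
and the two fields have the same residue field and the same value group.
Lemma~\ref{lem:kaplansky} gives~\emph{i)}.

By~\eqref{eq:unit}, the map $g(a)\mapsto g(\psi(c+u))$ is a motion of radius
$r_0$ of the countable field~$k(a)$, constant on~$k$. Extend it to $K$ by
Theorem~\ref{thm:extension}. We have $\sigma_u(a)=\psi(c+u)$, which
proves~\emph{ii)}.
\end{proof}

\section{Words in two $p$-adic maps}\label{sec:words}

In this section $K=\C_p$, for an arbitrary prime~$p$, and $n\ge2$. We write
$(x,y)$, with $x=(x_1,\dots,x_{n-1})$, for the coordinates on
$\Delta=(K^\circ)^n$. The variable $s\in K^\circ$ is a parameter. Tate
algebras carry the Gauss norm.

We view the elements of $\mathcal M=K^\circ\langle s,x,y\rangle^n$ as families
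of self-maps of~$\Delta$. Composition at fixed $s$ makes $\mathcal M$ a
monoid, and it is $1$-Lipschitz in each factor. We fix
$G_0,G_1\in\mathcal M$ such that, for $i=0,1$,
\begin{equation}\label{eq:G}
G_i\equiv\Big(i,\dots,i,\ y+p^4\big(i+(1+p^2s)y+y^2\big)\Big)\pmod{p^7}.
\end{equation}
A \emph{word} is a composition $G_{i_1}\circ\dots\circ G_{i_m}$ with $m\ge1$.
Let $\mathcal S$ be the closure of the set of words. It is stable under
composition. We first reduce to one variable.

\begin{lem}\label{lem:retraction}
After conjugating $G_0$ and $G_1$ by an invertible element of $\mathcal M$, we
may assume that \eqref{eq:G} still holds and that $\mathcal S$ contains the
map $\pi:(x,y)\mapsto(0,y)$.
\end{lem}

\begin{proof}
If $U$ and $U'$ are commuting operators of norm at most~$1$ with
$\|U-U'\|\le|p|$, then $\|U^{p^j}-U'^{p^j}\|\le|p|^{j+1}$. Let $U$ be the
operator $\varphi\mapsto\varphi\circ G_0$ of $K\langle s,x,y\rangle$. Since
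$G_0\equiv\pi\pmod p$, we can take $U'=U^p$ or $U'=U^2$. The first choice
shows that the iterates $G_0^{p^j}$ converge to some $\rho\in\mathcal S$. The
second shows that $\rho\circ\rho=\rho$.

Modulo $p^7$, the map $G_0$ has the form $(0,g(s,y))$ with
$g\equiv y\pmod p$. The same estimate, with $U'=1$, shows that the iterates
$g^{p^j}$ tend to~$y$. Hence $\rho\equiv\pi\pmod{p^7}$.

We linearize $\rho$ by H.~Cartan's method~\cite{Car}. Write
$\rho=(\rho',\rho'')$, where $\rho''$ is the last component, and put
$\theta=(x-\rho',\rho'')$. As $\rho$ is idempotent, we have
$\theta\circ\rho=(0,\rho'')=\pi\circ\theta$. Since $\theta$ is congruent to
the identity modulo~$p^7$, it is invertible, and conjugation by $\theta$
preserves~\eqref{eq:G}.
\end{proof}

We assume from now on that $\pi\in\mathcal S$. Let $\Gamma$ be the set of
$g\in K^\circ\langle s,y\rangle$ such that $(x,y)\mapsto(0,g(s,y))$ belongs
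to~$\mathcal S$. It is a closed monoid under composition. The maps
$\pi\circ G_i\circ\pi$ give two elements $g_0,g_1$ of $\Gamma$, with
\[g_i\equiv y+p^4\big(i+(1+p^2s)y+y^2\big)\pmod{p^7}.\]

For $g\in\Gamma$, let $g^*$ be the operator $\varphi\mapsto\varphi(s,g)$ of
$K\langle s,y\rangle$. We have $\|g^*-h^*\|=\|g-h\|$, so these operators form
a closed monoid~$\Gamma^*$ of operators of norm~$1$. Since
$\|g_i^*-1\|\le|p|^4$, we may put
\[\alpha=\log g_0^*,\qquad\beta=\log g_1^*.\]
The formula $\alpha=\lim_j p^{-j}\big((g_0^*)^{p^j}-1\big)$ shows that
$\alpha$ is a bounded $K\langle s\rangle$-linear derivation, and the same
holds for~$\beta$. We call such derivations \emph{vector fields}. A vector
field $\xi$ equals $\xi(y)\,\partial_y$. As $p^{4j}/j\in p^7\Z_p$ for $j\ge2$,
we have
\begin{equation}\label{eq:alpha}
\alpha(y)\equiv p^4\big((1+p^2s)y+y^2\big),\qquad
(\beta-\alpha)(y)\equiv p^4\pmod{p^7}.
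\end{equation}

\begin{defi}
A vector field $\xi$ is \textbf{tangent to $\Gamma$} if the distance from
$1+p^j\xi$ to $\Gamma^*$ is $o(|p|^j)$ as $j\to\infty$. We write
$\mathfrak g$ for the set of these vector fields.
\end{defi}

\begin{lem}\label{lem:tangent}
The set $\mathfrak g$ is a closed $\Q_p$-vector space. It contains $\alpha$
and $\beta$ and is stable under $\ad\alpha$.
\end{lem}

\begin{proof}
It is clear from the definition that $\mathfrak g$ is closed and stable under
division by~$p$. It is stable under addition, because
$(1+p^j\xi)(1+p^j\zeta)=1+p^j(\xi+\zeta)+O(|p|^{2j})$. The positive integers
are dense in~$\Z_p$, so $\mathfrak g$ is a $\Q_p$-vector space. It contains
$\alpha$ because $\exp(p^j\alpha)=(g_0^*)^{p^j}$, and it contains $\beta$ for
the same reason.

By density again, $\exp(t\alpha)\in\Gamma^*$ for all $t\in\Z_p$. Hence
$\mathfrak g$ is stable under conjugation by these operators. For
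$\xi\in\mathfrak g$, we conclude that
\[[\alpha,\xi]=\lim_{j\to\infty}p^{-j}
\big(\exp(p^j\alpha)\,\xi\,\exp(-p^j\alpha)-\xi\big)\in\mathfrak g.\qedhere\]
\end{proof}

By~\eqref{eq:alpha} and Hensel's lemma, the function $\alpha(y)$ vanishes on a
curve $y=y_0(s)$, with $y_0\in p^3K^\circ\langle s\rangle$. Put $v=y-y_0(s)$.
Then
\[\alpha(y)=\ell(s)\,(v+a_2v^2+a_3v^3+\cdots),\]
where $\ell$ and the $a_j$ lie in $K^\circ\langle s\rangle$ and
\begin{equation}\label{eq:ell}
\ell\equiv p^4(1+p^2s)\pmod{p^7},\qquad a_2\equiv1,\quad a_3\equiv0\pmod{p^2}.
\end{equation}

We say that a common zero of $q$ analytic functions of $q$ variables is
\emph{simple} if their Jacobian matrix is invertible there.

\begin{prop}\label{prop:saddlenode}
Let $s_0\in K^\circ$ be such that $\ell_0=\ell(s_0)$ is algebraic over~$\Q_p$.
There is $\xi\in\mathfrak g$ such that, with $\varphi=\xi(y)$, the point
$(s_0,y_0(s_0))$ is a simple zero of $(\varphi,\partial_y\varphi)$.
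\end{prop}

\begin{proof}
We work in $K\langle s\rangle[[v]]$. The equation $\alpha(w)=\ell w$ has a
unique solution of the form $w=v+w_2v^2+w_3v^3+\cdots$. Comparing coefficients
gives
\[w_2=-a_2\equiv-1,\qquad w_3=a_2^2-a_3/2\equiv1\pmod{p^2}.\]
In the formal coordinate $w$, we have $\alpha=\ell\,w\,\partial_w$. Write
\[\gamma=\beta-\alpha=\sum_{j\ge0}c_j(s)\,w^j\,\partial_w.\]
We have $\gamma(w)=\gamma(y)(1+2w_2v+3w_3v^2+\cdots)$ and
$v=w-w_2w^2+\cdots$. From~\eqref{eq:alpha} we get
\[c_0\equiv p^4,\qquad c_2\equiv p^4(3w_3-2w_2^2)\equiv p^4\pmod{p^5}.\]
In particular, $c_0(s_0)$ and $c_2(s_0)$ are not zero.

Let $M$ be the minimal polynomial of $\ell_0$ over~$\Q_p$. Put
$P(T)=T\,M(-T)$ and $\xi=P(\ad\alpha)\gamma$. By Lemma~\ref{lem:tangent},
$\xi$ belongs to~$\mathfrak g$. The operator $\ad\alpha$ multiplies
$w^j\partial_w$ by $(j-1)\ell$. Therefore
\[\xi(w)=\sum_{j\ge0}P\big((j-1)\ell\big)\,c_j\,w^j
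=-\ell M(\ell)\,c_0+\ell M(-\ell)\,c_2\,w^2+O(w^3).\]

By~\eqref{eq:ell}, $\ell_0$ and $\ell'(s_0)$ are not zero. As $\ell_0$ is a
simple root of~$M$, the constant term above has a simple zero at~$s_0$. Every
root $\lambda$ of $M$ is conjugate to $\ell_0$ over~$\Q_p$, so
$|\lambda-p^4|\le|p|^6$. On the other hand, $|-\ell_0-p^4|=|2p^4|>|p|^6$.
Hence $M(-\ell_0)\ne0$, and the coefficient of $w^2$ does not vanish at~$s_0$.

The function $\varphi$ is the quotient of $\xi(w)$ by the unit $\partial_yw$.
At the point $(s_0,y_0(s_0))$ we thus have $\varphi=\partial_y\varphi=0$,
while $\partial_s\varphi\ne0$ and $\partial_y^2\varphi\ne0$. The Jacobian
determinant there is $\partial_s\varphi\cdot\partial_y^2\varphi\ne0$.
\end{proof}

It remains to go back from vector fields to words.

\begin{thm}\label{thm:words}
Let $G_0,G_1\in\mathcal M$ satisfy~\eqref{eq:G}. For a dense set of parameters
$s\in K^\circ$, some word in $G_0$ and $G_1$ has a fixed point in $\Delta$ at
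which its differential has the eigenvalue~$1$.
\end{thm}

\begin{proof}
The statement is invariant under conjugation, so we may use
Lemma~\ref{lem:retraction}. We shall apply twice the following form of
Hensel's lemma. Suppose that a system $H\in K\langle z_1,\dots,z_q\rangle^q$
has a simple zero~$z$, and let $\varepsilon>0$. Then every system close enough
to $H$ has a simple zero within $\varepsilon$ of~$z$.

By~\eqref{eq:ell}, the map $s\mapsto p^{-6}(\ell(s)-p^4)$ is an isometric
bijection of~$K^\circ$. Since $\overline\Q_p$ is dense in~$\C_p$, the
parameters $s_0$ with $\ell(s_0)\in\overline\Q_p$ are dense. Fix one of them,
and fix $\varepsilon>0$.

Let $\xi$ and $\varphi$ be given by Proposition~\ref{prop:saddlenode}. As
$\xi$ is tangent to~$\Gamma$, there are $h_j\in\Gamma$ such that
$p^{-j}(h_j-y)$ tends to $\varphi$ in $K\langle s,y\rangle$. Take $h=h_j$ with
$j$ large. Then the system $(h-y,\ \partial_yh-1)$ has a simple zero
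$(s_1,y_1)$ with $|s_1-s_0|<\varepsilon$.

To $W\in\mathcal M$ we attach the system of $n+1$ functions of $(s,x,y)$
\[H_W=\big(W-(x,y),\ \det(D_{(x,y)}W-I)\big).\]
It depends continuously on~$W$. For $W=(0,h)$, it equals
\[\big(-x,\ h-y,\ (-1)^{n-1}(\partial_yh-1)\big),\]
and $(s_1,0,y_1)$ is a simple zero. Now $(0,h)$ belongs to $\mathcal S$, so it
is a limit of words. For some word~$W$, the system $H_W$ therefore has a zero
with $|s-s_0|<\varepsilon$.
\end{proof}

\section{Applications to the stability of dynamical systems}\label{sec:dyn}

We return to an arbitrary field~$K$.

\begin{defi}
An \textbf{algebraic family} consists of an integral $K$-variety~$S$, a
locally closed subscheme $X$ of $\PP^m\times S$, and finitely many
$S$-morphisms $f_i:X_i\to X$, where each $X_i$ is open in~$X$.

Two parameters $a,b\in S(K)$ are \textbf{conjugate} if there is a
homeomorphism between the Berkovich spaces $X_{a,\check K}^\an$ and
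$X_{b,\check K}^\an$ which induces a bijection on $\check K$-points and
carries each $f_{i,a}$, with its domain, to~$f_{i,b}$. A parameter is
\textbf{structurally stable} if it is conjugate to all nearby parameters.
\end{defi}

This covers endomorphisms, rational maps and actions of finitely generated
groups. The structurally stable parameters form an open subset of~$S(K)$.

\begin{lem}\label{lem:transport}
Let $L$ be $K$ or $\check K$. Suppose that the family is defined over a
subfield~$k$ of~$K$. Let $\sigma$ be an isometric $k$-automorphism of $L$
which sends $a\in S(K)$ to $b\in S(K)$. Then
$[z_0:\dots:z_m]\mapsto[\sigma z_0:\dots:\sigma z_m]$ is an isometry of
$\PP^m(L)$. It extends to a homeomorphism of $\PP_L^{m,\an}$ which carries
$X_{a,L}^\an$ to $X_{b,L}^\an$ and each $f_{i,a}$ to~$f_{i,b}$.
\end{lem}

\begin{proof}
The first assertion is clear. On an affine chart, we send a seminorm
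$|\cdot|_z$ to the seminorm $P\mapsto|\sigma^{-1}P|_z$, where $\sigma^{-1}$
acts on the coefficients of~$P$. This is a homeomorphism which extends the
given map. Finally, $\sigma$ transforms the equations of $X_a$, of the
$X_{i,a}$ and of the $f_{i,a}$ into the corresponding equations at~$b$.
\end{proof}

\begin{thm}\label{thm:dichotomy}
The following properties are equivalent:
\begin{enumerate}[\it i)]
\item the field $K$ is rich;
\item in every algebraic family, the structurally stable parameters form a
dense open subset of~$S(K)$.
\end{enumerate}
When they hold, on a dense open set of parameters the conjugacies can be
chosen isometric on $\check K$-points.
\end{thm}

\begin{proof}
An algebraic family is defined over a finitely generated subfield. So
\emph{i)} implies \emph{ii)} and the last assertion, by
Theorem~\ref{thm:homogeneous}~\emph{i)} and Lemma~\ref{lem:transport}.

Suppose that $K$ is not rich. There are an integer $N$ and a subfield~$k$,
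generated by non-zero elements $t_1,\dots,t_q$, such that every polydisc of
$K^N$ meets a hypersurface defined over~$k$. Let $S$ be the torus with
coordinates $u_1,\dots,u_N$, and let $X=\PP^1\times S$. Consider the
automorphisms
\[z\mapsto z+1,\qquad z\mapsto t_jz,\qquad z\mapsto u_iz.\]
Let $R$ be the subring of $k[u]$ generated by the $t_j$ and the~$u_i$. For
every $P\in R$, the translation $z\mapsto z+P(u)$ is a word $w_P$ in these
automorphisms and their inverses. Indeed, the polynomials with this property
form an additive group which contains~$1$. Conjugation shows that this group
is stable under multiplication by $t_j$ and~$u_i$.

Let $B\subset S(K)$ be a polydisc. Clearing denominators, we find a non-zero
$P\in R$ and $a\in B$ with $P(a)=0$. There is also $b\in B$ with $P(b)\ne0$.
The word $w_P$ is the identity at $a$ but not at~$b$, so $a$ and $b$ are not
conjugate. Hence no parameter is structurally stable.
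\end{proof}

\begin{cor}
Suppose that $K$ is rich. On a dense open subset of $\End_d(\PP^n)(K)$, each
map has a neighbourhood on which all of the following are constant: the number
of cycles of each period, the absolute values of their multipliers, and the
topological entropy on $\PP^{n,\an}_{\check K}$.
\end{cor}

\begin{proof}
These data are preserved by the isometric automorphisms of
Theorem~\ref{thm:homogeneous}~\emph{i)}.
\end{proof}

In residue characteristic zero, we obtain the full analogue of the theorem of
Ma\~n\'e, Sad and Sullivan, with no extension of scalars.

\begin{thm}\label{thm:motion}
Suppose that $K$ has residue characteristic zero, and is rich and well
generated. For instance, $K$ may be the completed field of complex Puiseux
series. In every algebraic family, there is a dense open set of parameters $a$
with the following property. There are an analytic chart $\psi$ from
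$\{|u|<r\}$ onto a neighbourhood of $a=\psi(0)$, and bijections
\[h_u:X_a(K)\longrightarrow X_{\psi(u)}(K)\qquad(|u|<r),\]
such that:
\begin{enumerate}[\it i)]
\item $h_u$ is an isometry and moves points by at most $|u|/r$;
\item for every $z\in X_a(K)$, the map $u\mapsto h_u(z)$ is analytic on the
whole of $\{|u|<r\}$;
\item $h_u$ extends to a homeomorphism $X_a^\an\to X_{\psi(u)}^\an$ which
carries each $f_{i,a}$ to $f_{i,\psi(u)}$.
\end{enumerate}
\end{thm}

\begin{proof}
Descend the family to a finitely generated subfield, and take the motion
$\Phi$ of Theorem~\ref{thm:homogeneous}~\emph{ii)}. Put $\psi(u)=\sigma_u(a)$
and
\[h_u([z_0:\dots:z_m])=[\Phi(z_0)(u):\dots:\Phi(z_m)(u)].\]
The coordinates converge for $|u|<r$ and have no common zero, which
gives~\emph{ii)}. The other assertions follow from Lemmas~\ref{lem:auto}
and~\ref{lem:transport}.
\end{proof}

To finish, we take $K=\C_p$ and fix $n,d\ge2$. In the affine coordinates
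$(x,y)$ of Section~\ref{sec:words}, an endomorphism of degree $d$ is written
$(P_1/P_0,\dots,P_n/P_0)$, with $\deg P_j\le d$. Let $\mathcal U$ be the set
of those which can be written with
\begin{equation}\label{eq:U}
P_0\equiv1,\qquad p^7P_j\equiv x_j^2-x_j\quad(1\le j<n),\qquad
P_n\equiv y-p^4(x_1+y+y^2),
\end{equation}
all congruences being modulo $p^7K^\circ[x,y]$. These conditions define a
non-empty open set of coefficients, and being an endomorphism is a dense
Zariski open condition. So $\mathcal U$ is a non-empty open subset of
$\End_d(\PP^n)(\C_p)$.

\begin{thm}\label{thm:Cp}
For a dense set of maps $f\in\mathcal U$, some iterate $f^m$ has a fixed point
at which its differential has the eigenvalue~$1$, the other $n-1$ eigenvalues
having absolute value greater than~$1$.
\end{thm}

\begin{proof}
Let $f\in\mathcal U$. Define $f_s$ by replacing $P_n$ with $P_n-p^6sy$. For
small~$s$, the map $f_s$ belongs to~$\mathcal U$, and it tends to $f$ as
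$s\to0$. Since $P_0$ is invertible in $K^\circ\langle x,y\rangle$, the
components $F_1,\dots,F_n$ of $f_s$ lie in $K\langle s,x,y\rangle$. Modulo
$p^7$, they satisfy
\[p^7F_j\equiv x_j^2-x_j\quad(j<n),\qquad
F_n\equiv y-p^4\big(x_1+(1+p^2s)y+y^2\big).\]

We construct two inverse branches of~$f_s$. Consider the equations
\[p^7F_j(s,G)=p^7x_j\quad(j<n),\qquad F_n(s,G)=y,\]
with unknown $G\in\mathcal M$. For $i=0,1$, the map $(i,\dots,i,y)$ is a
solution modulo~$p$. The Jacobian matrix there is congruent to
$\operatorname{diag}(\pm1,\dots,\pm1,1)$. Hensel's lemma gives a solution
$G_i=(X_1,\dots,X_{n-1},Y)$ congruent to this map modulo~$p$.

We have $X_j(X_j-1)\equiv0\pmod{p^7}$, and one of the two factors is a unit.
Hence $X_j\equiv i\pmod{p^7}$. The last equation now reads
\[Y\equiv y+p^4\big(i+(1+p^2s)Y+Y^2\big)\pmod{p^7}.\]
It shows that $Y\equiv y\pmod{p^4}$, so we may replace $Y$ by $y$ on the
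right. Thus $G_0$ and $G_1$ satisfy~\eqref{eq:G}.

By Theorem~\ref{thm:words}, there are arbitrarily small $s$ for which a
word~$W$, say of length~$m$, has a fixed point $z$ with eigenvalue~$1$. The
matrix $DW(z)$ is congruent to $\operatorname{diag}(0,\dots,0,1)$ modulo~$p$,
so its other eigenvalues have absolute value less than~$1$. Since
$f_s^m\circ W$ is the identity of~$\Delta$, the point $z$ is fixed by $f_s^m$,
and $Df_s^m(z)=DW(z)^{-1}$.
\end{proof}

\begin{cor}\label{cor:Cp}
For all $n,d\ge2$, structural stability is not dense in
$\End_d(\PP^n)(\C_p)$. More precisely, every non-empty open subset of
$\mathcal U$ contains two maps which are not conjugate by any bijection of
$\PP^n(L)$, for any field $L$ containing~$\C_p$.
\end{cor}

\begin{proof}
For every $f\in\End_d(\PP^n)(\C_p)$, the fixed point scheme of $f^m$ is finite
of length $N_m=1+d^m+\dots+d^{mn}$. It is reduced at a point if and only if
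$1$ is not an eigenvalue there. By Theorem~\ref{thm:Cp}, the given open set
contains a map $f$ such that $f^m$ has fewer than $N_m$ fixed points, for
some~$m$.

The maps $g$ such that $g^m$ has exactly $N_m$ fixed points form a Zariski
open set. This set contains $[z_0^d:\dots:z_n^d]$, so it is dense. The given
open set therefore contains such a map~$g$. The numbers of fixed points do not
change when $\C_p$ is replaced by~$L$, and they distinguish $f$ from~$g$.
\end{proof}

\begin{rem}
The periodic points of Theorem~\ref{thm:Cp} have an expanding direction, so
they lie in the Julia set. This has no counterpart in one variable, where a
periodic point with multiplier~$1$ always belongs to the non-archimedean Fatou
set.
\end{rem}

\begin{thebibliography}{MSS83}

\bibitem[BL22]{BL} R.~L. Benedetto and J.~Lee.
$J$-stability in non-archimedean dynamics.
\emph{Adv. Math.}, 397, 2022. arXiv:2102.05841.

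\bibitem[BT17]{BT} F.~Bianchi and J.~Taflin.
Bifurcations in the elementary Desboves family.
\emph{Proc. Amer. Math. Soc.}, 145, 2017.

\bibitem[Buz97]{Buz} G.~T. Buzzard.
Infinitely many periodic attractors for holomorphic maps of 2 variables.
\emph{Ann. of Math.}, 145, 1997.

\bibitem[CX18]{CX} S.~Cantat and J.~Xie.
Algebraic actions of discrete groups: the $p$-adic method.
\emph{Acta Math.}, 220, 2018.

\bibitem[Car86]{Car} H.~Cartan.
Sur les r\'etractions d'une vari\'et\'e.
\emph{C. R. Acad. Sci. Paris}, 303, 1986.

\bibitem[Duj17]{Duj} R.~Dujardin.
Non-density of stability for holomorphic mappings on $\PP^k$.
\emph{J. \'Ec. polytech. Math.}, 4, 2017.

\bibitem[GI99]{GI} A.~S. Gorodetski and Yu.~S. Ilyashenko.
Certain new robust properties of invariant sets and attractors of dynamical
systems. \emph{Funct. Anal. Appl.}, 33, 1999.

\bibitem[Hal14]{Hal} I.~Halupczok.
Non-Archimedean Whitney stratifications.
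\emph{Proc. Lond. Math. Soc.}, 109, 2014.

\bibitem[Kap42]{Kap} I.~Kaplansky.
Maximal fields with valuations.
\emph{Duke Math. J.}, 9, 1942.

\bibitem[Kiw06]{Kiw} J.~Kiwi.
Puiseux series polynomial dynamics and iteration of complex cubic polynomials.
\emph{Ann. Inst. Fourier}, 56, 2006.

\bibitem[Lee15]{Lee} J.~Lee.
$J$-stability of immediately expanding rational maps in non-Archimedean
dynamical systems. arXiv:1505.04250, 2015.

\bibitem[MSS83]{MSS} R.~Ma\~n\'e, P.~Sad and D.~Sullivan.
On the dynamics of rational maps.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 16, 1983.

\bibitem[MS98]{McS} C.~T. McMullen and D.~Sullivan.
Quasiconformal homeomorphisms and dynamics III.
\emph{Adv. Math.}, 135, 1998.

\bibitem[Poi13]{Poi} J.~Poineau.
Les espaces de Berkovich sont ang\'eliques.
\emph{Bull. Soc. Math. France}, 141, 2013.

\bibitem[Poo14]{Poo} B.~Poonen.
$p$-adic interpolation of iterates.
\emph{Bull. Lond. Math. Soc.}, 46, 2014.

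\bibitem[Sil17]{Sil} T.~Silverman.
A non-archimedean $\lambda$-lemma. arXiv:1712.01372, 2017.

\bibitem[Sma66]{Sma} S.~Smale.
Structurally stable systems are not dense.
\emph{Amer. J. Math.}, 88, 1966.

\bibitem[Tem21]{Tem} M.~Temkin.
Topological transcendence degree.
\emph{J. Algebra}, 568, 2021.

\end{thebibliography}

\end{document}
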